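\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{que}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{notn}[theo]{Notation}
\newtheorem{rems}[theo]{Remarks}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Witness curves of bounded genus]{Witness curves of bounded genus and the converse of the Graber--Harris--Starr theorem}
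\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a smooth complex projective variety. Graber, Harris, Mazur and Starr showed that for each $d$ there is a family of curves on $B$ which detects whether a proper morphism $X\to B$ of relative dimension at most $d$ contains a rationally connected subfamily. The genus of their curves increases with $d$. We find the order of growth of the least possible genus for every $B$. When $B$ is rationally connected, rational curves suffice for all $d$. In general the least genus is constant if the rational quotient of $B$ has dimension at most one, and it grows linearly in $d$ otherwise. We apply this to rational points on rationally connected varieties over function fields of complex curves.
\end{abstract}

\maketitle

\section{Introduction}

Varieties in this article are irreducible, and they are defined over $\C$ when no other field is named. We call a variety \textit{rationally connected} if it is geometrically integral and a smooth projective model of it is rationally connected. A point is an example.

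Let $B$ be a smooth projective variety of positive dimension and $\pi\colon X\to B$ a proper morphism. The \textit{relative dimension} of $\pi$ is the dimension of its generic fiber. A \textit{pseudosection} of $\pi$ is a closed subvariety of $X$ which dominates $B$ and has rationally connected generic fiber. A \textit{lift} of a morphism $h\colon C\to B$ from a smooth projective curve is a morphism $s\colon C\to X$ with $\pi\circ s=h$.

The theorem of Graber, Harris and Starr (\cite{GHS}) implies that every curve lifts when $\pi$ has a pseudosection. Graber, Harris, Mazur and Starr (\cite{GHMS}) proved the converse, in a form where only one family of curves needs to be tested. By a \textit{family of curves on $B$} we mean a smooth projective family $\mathcal C\to M$ of connected curves over a variety, together with a dominant morphism $\mathcal C\to B$. We call it a \textit{$d$-witness family} if every proper $\pi\colon X\to B$ of relative dimension at most $d$ to which a very general member lifts has a pseudosection. By \cite[Theorem 1.3]{GHMS} such families exist for every $d$, so we may define
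\[\gamma_B(d)=\text{the least genus of a $d$-witness family on }B.\]
The curves of \cite{GHMS} are complete intersections, whose genus increases rapidly with $d$. The dependence on $d$ is raised as a problem in \cite[Section 7.3]{GHMS}; see also \cite[Questions 1.14 and 1.15]{Qu}. For the genus, the problem reads as follows.

\begin{que}\label{question}
Can the genus of a $d$-witness family be bounded independently of $d$? If it cannot, how fast does $\gamma_B(d)$ grow?
\end{que}

We answer this question for every $B$. The difficulty is that positive genus plays an essential role in the known proof. That proof degenerates a curve so that it contains many triangles, and the obstruction to lifting is that a lift has to close up around each triangle. A degeneration of a rational curve is a tree, so it produces no such obstruction. Nevertheless we have the following.

\begin{theo}\label{rc:intro}
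(cf.~Theorem \ref{sections}) Let $B$ be a smooth projective rationally connected variety. For every $d\geq 0$ there is a $d$-witness family of rational curves on $B$. In particular, if every morphism $\PP^1\to B$ lifts to a given proper $B$-scheme $X$, then $X\to B$ has a pseudosection.
\end{theo}

No rationality or unirationality of $B$ is assumed. The proof keeps the induction on $d$ from \cite{GHMS}, and replaces the triangles by a criterion for a fibration with non-uniruled fibers to be a product (Proposition \ref{key}). Suppose a general rational curve lifts through a general point of a fiber. We show with the minimal model program that the lift is unique, so that each rational curve identifies two fibers birationally. We then use the structure of birational automorphism groups of non-uniruled varieties to show that this identification depends only on the endpoints of the curve.

For an arbitrary $B$, let $B\dashrightarrow R$ be the maximal rationally connected fibration. We take $R$ smooth and projective and call it the \textit{rational quotient} of $B$. It is not uniruled, by \cite{GHS}. The behavior of $\gamma_B$ is decided by the dimension of $R$.

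\begin{theo}\label{main}
Let $B$ be a smooth projective variety of positive dimension with rational quotient $R$.
\begin{enumerate}
\item If $R$ is a point, then $\gamma_B(d)=0$ for all $d\geq 0$.
\item If $R$ is a curve, then $\gamma_B(d)$ equals the genus of $R$ for all $d\geq 0$.
\item If $\dim R\geq 2$, then there is a constant $c_B$ such that
\[d+2\leq \gamma_B(d)\leq c_B(d+1)\qquad\text{for all }d\geq 0.\]
\end{enumerate}
\end{theo}

Parts (1) and (2) are proved in Section \ref{witnesssection}, and part (3) in Section \ref{highersection}.

\subsection{Applications to rational points}
Following \cite{GHMS2}, a morphism $X\to V$ over a field $K$ is called \textit{arithmetically surjective} if $X(L)\to V(L)$ is onto for every finite extension $L/K$. When $K$ is the function field of a complex curve and $V$ is rationally connected, it is enough to test the single field $K$.

\begin{cor}\label{arith}
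Let $K$ be the function field of a complex curve, $V$ a smooth projective rationally connected variety over $K$, and $X\to V$ a proper morphism. If the image of $X(K)$ contains $U(K)$ for some dense open $U\subseteq V$, then $X\to V$ is arithmetically surjective.
\end{cor}

When the fibers contain no rational curves, a pseudosection is the same as a rational section. Theorem \ref{rc:intro} then becomes a specialization theorem from $\C(B)$ to $\C(t)$.

\begin{cor}\label{torsors}
Let $B$ be rationally connected and $X\to B$ a proper morphism of relative dimension at most $d$ whose geometric generic fiber contains no rational curve. If the generic fiber has no $\C(B)$-point, then its pullback along a very general member of the family in Theorem \ref{rc:intro} has no $\C(t)$-point. This applies to every nontrivial torsor under an abelian variety of dimension at most $d$ over $\C(B)$.
\end{cor}

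\begin{rems}
(1.) Earlier results with rational test curves concern special fibers or special bases. Graber and Starr (\cite{GS}) treated families of abelian varieties, and Qu (\cite{Qu}) treated schemes finite over abelian schemes. Koll\'ar (\cite{Kol08}) studied lifts of graphs of rational functions in connection with Diophantine subsets of $\C(t)$.

(2.) As in \cite{GHMS}, our conclusion is that a pseudosection exists. We do not prove that every lift of a very general witness curve lies in a pseudosection, which is known in the settings of \cite{GS} and \cite{Qu}. We also do not determine the best constant $c_B$.
\end{rems}

\section{Lifting curves to fibrations}\label{liftsection}

\subsection{Generic points and pseudosections}
We will handle very general points by means of fields of definition.

\begin{notn}
The letter $k$ denotes a countable algebraically closed subfield of $\C$ over which the data under discussion are defined. A complex point of a $k$-variety is \textit{$k$-generic} if it lies on no proper closed subset defined over $k$. We write $k(x)$ for the field of definition of a point $x$. A morphism from a fixed curve is regarded as a point of the corresponding scheme of morphisms.
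\end{notn}

Any two $k$-generic points of a $k$-variety are conjugate under $\Aut(\C/k)$. Hence a very general member of a family of curves lifts to $X$ if and only if one $k$-generic member does. The smallest closed subset of $X$ that is defined over $k$ and contains such a lift is a variety dominating $B$. It therefore makes no difference whether $X$ is required to be a variety in the definition of a witness family.

We will use the following consequence of the results of \cite{GHMS}. Numbered statements of that paper are cited from its arXiv version.

\begin{theo}\label{ghms}
(\cite[Theorem 1.3 and Proposition 2.6]{GHMS}) A proper morphism $X\to B$ to a smooth projective variety has a pseudosection if and only if every morphism from a smooth projective curve to $B$ lifts to $X$.
\end{theo}

\subsection{Fibrations with non-uniruled fibers}
A curve in a $B$-scheme is \textit{vertical} if it maps to a point of $B$.

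\begin{defn}
Let $Z\to B$ be a surjective morphism of smooth projective varieties, possibly with disconnected fibers. We say $Z$ is \textit{non-uniruled over $B$} if a $k$-generic point of $Z$ lies on no vertical rational curve.
\end{defn}

Uniruledness is invariant under smooth deformation (\cite[IV.1]{Kol96}), so it is equivalent to ask that no component of a smooth fiber be uniruled. Generically finite morphisms satisfy the condition. The next lemma, which is a reduction made in \cite{GHMS}, lets us work with such fibrations only.

\begin{lem}\label{reduction}
Let $X\to B$ be proper of relative dimension at most $d$, and suppose a $k$-generic member $h$ of a family of curves on $B$ lifts to $X$. Then there is a variety $Z$, defined over $k$ and non-uniruled over $B$ of relative dimension at most $d$, such that
\begin{enumerate}
\item $h$ has a lift to $Z$ whose image contains a $k$-generic point, and
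\item if $Z\to B$ has a pseudosection, then so does $X\to B$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W\subseteq X$ be the smallest $k$-subvariety containing the lift, and let $E$ be the algebraic closure of $k(B)$ in $k(W)$. A smooth projective model of $k(W)/E$ has a maximal rationally connected fibration defined over $E$ (\cite[IV.5]{Kol96}), and the base of this fibration is not uniruled by \cite{GHS}. Choosing models over $k$, we obtain morphisms of smooth projective varieties $W'\to Z\to B$ and a birational $B$-morphism $W'\to W$. Here $Z$ is non-uniruled over $B$, and $W'\to Z$ has rationally connected generic fiber.

The lift of $h$ passes through a $k$-generic point of $W$, so it induces lifts to $W'$ and to $Z$. This gives (1). If $Z\to B$ has a pseudosection, then by Theorem \ref{ghms} every curve mapping to $B$ lifts to $Z$, and from there to $W'$ and to $X$. The same theorem now gives (2).
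\end{proof}

\begin{lem}\label{rigid}
Let $Z$ be non-uniruled over $B$ of relative dimension $e$, and let $\Gamma$ be a smooth projective curve, all defined over $k$. Let $s$ be a lift of $\sigma\colon\Gamma\to B$ whose image contains a $k$-generic point of $Z$. Then $\trdeg(k(s)/k(\sigma))\leq e$.
\end{lem}

\begin{proof}
Take $t\in\Gamma$ generic over $\overline{k(s)}$. Then $s(t)$ is $k$-generic, so it lies on no vertical rational curve. By bend-and-break (\cite[Lemma 3.2]{GHMS}), a positive-dimensional family of lifts of $\sigma$ taking the value $s(t)$ at $t$ would produce such a curve. Hence $s$ is algebraic over $k(\sigma,t,s(t))$. The point $s(t)$ lies in the $e$-dimensional fiber over $\sigma(t)$, and therefore
\[\trdeg(k(s)/k(\sigma))=\trdeg(k(s,t)/k(\sigma,t))\leq e.\qedhere\]
\end{proof}

Our last tool belongs to adjunction theory, in the birational form developed by Fujita (\cite{Fuj}) and H\"oring (\cite{Hor}).

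\begin{prop}\label{adjunction}
Let $Y$ be non-uniruled over $\PP^n$, where $n\geq 1$, and let $H$ be the pullback of a hyperplane. If $K_Y+nH$ is not pseudoeffective, then $Y$ is birational over $\PP^n$ to $Y_0\times\PP^n$ for some smooth projective variety $Y_0$.
\end{prop}

The proof consists of cutting a Mori fiber by hyperplanes, and we postpone it to Appendix \ref{appendix}. To verify the hypothesis we will use two standard facts (\cite[II.3]{Kol96}). A rational curve through a $k$-generic point of a smooth projective $k$-variety is free. A free rational curve has anticanonical degree at least $2$, and every pseudoeffective divisor has nonnegative degree on it.

\section{Producing witness curves in rationally connected fibrations}\label{witnesssection}

In this section we prove the following version of Theorem \ref{rc:intro} over a fixed curve.

\begin{theo}\label{sections}
Let $\rho\colon B\to\Gamma$ be a surjective morphism from a smooth projective variety to a smooth projective curve, with rationally connected generic fiber. For every $d\geq 0$ there is an irreducible family $\cH_d$ of sections of $\rho$ which is a $d$-witness family on $B$.
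\end{theo}

The members of $\cH_d$ will be smoothings of combs, each made of a member of $\cH_{d-1}$ and $d+1$ rational curves in fibers of $\rho$. These rational curves are taken from families of the following kind.

\begin{defn}
Let $V$ be a smooth projective variety and $b\in V$. A \textit{connecting family at $b$} is a variety $T$ with a morphism $T\times\PP^1\to V$, written $(\varphi,x)\mapsto\varphi(x)$, such that $\varphi(0)=b$ for all $\varphi$ and the map $T\to V$, $\varphi\mapsto\varphi(\infty)$, is dominant with geometrically irreducible generic fiber.
\end{defn}

\begin{theo}\label{kollar}
(Koll\'ar, \cite{Kol00,Kol03}; see also \cite{KS}) A smooth projective rationally connected variety over an algebraically closed field of characteristic zero has a connecting family at each of its points.
\end{theo}

Irreducibility is sometimes stated for the generic fiber of $T\times\PP^1\to V$. One passes to our form by replacing $T$ with $T\times(\PP^1\setminus\{0\})$ and reparametrizing. The main step in the proof of Theorem \ref{sections} is the next result.

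\begin{prop}\label{key}
Let $Y$ be non-uniruled over $V$, and let $b\in V$ be a point over which $\pi\colon Y\to V$ is smooth. Let $F$ be a connected component of $\pi^{-1}(b)$ and $T$ a connecting family at $b$. Suppose that for very general $(y,\varphi)\in F\times T$ the curve $\varphi$ has a lift $\widetilde\varphi$ with $\widetilde\varphi(0)=y$. Then $Y$ is birational over $V$ to $F\times V$.
\end{prop}

We prove this in Sections \ref{transportsection} and \ref{independencesection}. The families $\cH_d$ are constructed in Section \ref{combsection}, and the proof of Theorem \ref{sections} is completed in Section \ref{proofsection}.

\subsection{Transport along rational curves}\label{transportsection}
In this subsection and the next we keep the hypotheses of Proposition \ref{key}, with all data defined over $k$. We write $V^\circ$ for the open set over which $\pi$ is smooth, and $Y_v$ for the fiber over $v$.

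\begin{lem}\label{covers}
Let $V'\to V$ be a generically finite morphism of varieties which is \'etale at a point $b'$ over $b$. Suppose a very general $\varphi\in T$ lifts to a rational map $\varphi'\colon\PP^1\dashrightarrow V'$ with $\varphi'(0)=b'$. Then $V'\to V$ is birational.
\end{lem}

\begin{proof}
We may replace $V'$ by the normalization of $V$ in $\C(V')$, so that $\varphi'$ is a morphism. Since $V'\to V$ is \'etale at $b'$, the lift $\varphi'$ is unique. Thus $\varphi\mapsto\varphi'(\infty)$ is a rational map $T\dashrightarrow V'$ over $V$. This gives $\C(V)\subseteq\C(V')\subseteq\C(T)$, and $\C(V)$ is algebraically closed in $\C(T)$ by the definition of a connecting family.
\end{proof}

Applying the lemma to the Stein factorization of $\pi$, we see that $\pi$ has connected fibers. In particular $F=Y_b$.

\begin{lem}\label{transport}
Let $\varphi\in T$ be $k$-generic and put $k'=\overline{k(\varphi)}$.
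\begin{enumerate}
\item The component of $Y\times_V\PP^1$ dominating $\PP^1$ is birational over $\PP^1$ to a product.
\item There is a birational map $g_\varphi\colon F\dashrightarrow Y_{\varphi(\infty)}$, defined over $k'$, with the following property. For every $k'$-generic $y\in F$ there is exactly one lift $\widetilde\varphi$ with $\widetilde\varphi(0)=y$, and it satisfies $\widetilde\varphi(\infty)=g_\varphi(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y_\varphi\to\PP^1$ be a resolution of the component in (1) which is an isomorphism over $\varphi^{-1}(V^\circ)$. This open set contains $0$ and $\infty$, and $Y_\varphi$ is non-uniruled over $\PP^1$.

Let $y\in F$ be $k'$-generic. Then $(y,\varphi)$ is $k$-generic in $F\times T$, so by hypothesis $Y_\varphi$ has a section $S$ through $y$. The smallest $k'$-subvariety containing $S$ contains $F$ and dominates $\PP^1$, so it equals $Y_\varphi$. It follows that $S$ is free, and
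\[(K_{Y_\varphi}+F)\cdot S\leq -2+1<0.\]
Proposition \ref{adjunction} with $n=1$ gives a birational map $\theta\colon Y_\varphi\dashrightarrow Y_0\times\PP^1$ over $\PP^1$. We may take it to be defined over $k'$, since $k'$ is algebraically closed. This proves (1).

An exceptional divisor over a smooth variety is ruled (\cite[VI.1]{Kol96}). The fibers of $Y_\varphi$ over $0$ and $\infty$ are not uniruled, so $\theta$ is an isomorphism at their generic points and maps both of them birationally to $Y_0$. Let $g_\varphi$ be the resulting birational map between them. Write $\theta(y)=(y_0,0)$. The point $y_0$ is $k'$-generic in the non-uniruled variety $Y_0$, so it lies on no rational curve. Hence $\theta$ takes every section through $y$ to $\{y_0\}\times\PP^1$, and (2) follows.
\end{proof}

For $k$-generic $(y,\varphi)$, uniqueness shows that $\widetilde\varphi(\infty)$ is fixed by $\Aut(\C/k(y,\varphi))$. The maps $g_\varphi$ therefore fit together into a rational map
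\[g\colon F\times T\dashrightarrow Y,\qquad (y,\varphi)\mapsto g_\varphi(y).\]

\subsection{Independence of the curve}\label{independencesection}
We now show that $g_\varphi$ depends only on $\varphi(\infty)$. By Theorem \ref{hanamura} below, the only way it could move is through the action of an abelian variety on the fiber. We rule this out using the Albanese map.

\begin{lem}\label{albanese}
There is an abelian variety $A_0$ and a morphism $\alpha\colon Y\to A_0$ whose restriction to a general fiber $Y_v$ is an Albanese map of $Y_v$ followed by an isogeny and a translation.
\end{lem}

\begin{proof}
Let $\cA\to V^\circ$ be the relative Albanese scheme, and let $\eta$ be the generic point of $V$. By Lemma \ref{transport}(1), the generic fiber of $\varphi^*\cA$ is constant for very general $\varphi$. So for every $N\geq1$, the finite \'etale cover $\cA[N]\to V^\circ$ becomes trivial after pullback along $\varphi$. By Lemma \ref{covers}, each component of $\cA[N]$ is birational to $V$. In other words, all torsion points of $\cA_\eta$ are defined over $\C(V)$.

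The quotient of $\cA_\eta$ by its $\C(V)/\C$-trace has a finitely generated group of rational points, by the Lang--N\'eron theorem (\cite{LN}). All of its torsion points are rational, so this quotient is zero. Hence there is an isogeny from $\cA_\eta$ to a constant abelian variety $A_0$.

Choose a zero-cycle $\zeta$ of degree $m>0$ on $Y_\eta$. Sending $y$ to the Albanese class of $m[y]-\zeta$ gives a morphism $Y_\eta\to\cA_\eta$, and so a rational map $\alpha\colon Y\dashrightarrow A_0$. It is a morphism because $Y$ is smooth.
\end{proof}

\begin{theo}\label{hanamura}
(Hanamura \cite{Han}, Matsumura \cite{Mat}) Every non-uniruled variety has a smooth projective model $Y'$ such that $A=\Aut^0(Y')$ is an abelian variety and has countable index in $\Bir(Y')$. The induced homomorphism $A\to\Alb(Y')$ has finite kernel.
\end{theo}

More precisely, Hanamura shows that for a suitable model the graphs of birational self-maps form a group scheme with identity component $A$ inside the reduced Hilbert scheme of $Y'\times Y'$. This scheme has countably many components. The last assertion is the theorem of Matsumura and Nishi, and it implies that the Albanese map is finite on every $A$-orbit.

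\begin{proof}[Proof of Proposition \ref{key}]
Enlarge $k$ so that $\alpha$ is defined over it. Fix a $k$-generic point $v\in V$. The fiber $T_v$ of $T\to V$ is irreducible. Let $Y'$ be a model of $Y_v$ as in Theorem \ref{hanamura}, with abelian variety $A$. Choose a countable algebraically closed field $k_1\supseteq k(v)$ over which the birational map $Y_v\dashrightarrow Y'$ is defined, and fix a $k_1$-generic point $y\in F$.

Let $\varphi\in T_v$ be generic over $\overline{k_1(y)}$. Then $y$ is generic over $\overline{k_1(\varphi)}$. Thus $g_\varphi(y)$ is a $k_1$-generic point of $Y_v$, and we may view it as a point of $Y'$. The birational maps $F\dashrightarrow Y'$ form countably many cosets $Ag_1,Ag_2,\ldots$. If $g_\varphi\in Ag_i$, then $g_i$ is defined at $y$ and
\[g_\varphi(y)\in A\cdot g_i(y).\]
On the other hand, $y$ and $g_\varphi(y)$ lie on the rational curve $\widetilde\varphi$, so
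\[\alpha(g_\varphi(y))=\alpha(y).\]
Since $\alpha$ is finite on each $A$-orbit, these two conditions leave only countably many possible values for $g_\varphi(y)$. The rational map $\varphi\mapsto g(y,\varphi)$ on the irreducible variety $T_v$ is therefore constant.

We conclude that $g$ factors through a rational map $F\times V\dashrightarrow Y$ over $V$. Over the point $v$ this map equals $g_\varphi$, so it is birational.
\end{proof}

\subsection{Combs}\label{combsection}
We return to the fibration $\rho\colon B\to\Gamma$ of Theorem \ref{sections}. If $B=\Gamma$ there is nothing to prove, so we assume $\dim B\geq 2$.

Every section of $\rho$ lies in the smooth locus of $\rho$. We call a section $\sigma$ \textit{free} if $H^1(\Gamma,\sigma^*T_{B/\Gamma}(-x))=0$ for general $x\in\Gamma$. Free sections form a smooth open subscheme of the scheme of sections, and the members of each of its components sweep out a dense subset of $B$. Free sections exist: there is a section by \cite{GHS}, and one makes it free by attaching very free curves in fibers and smoothing (\cite{KMM}, \cite[IV.6]{Kol96}).

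Apply Theorem \ref{kollar} over $\overline{\C(B)}$ to the fiber of $\rho$ through the generic point of $B$, and spread out. After shrinking, we obtain a variety $\cT$ parametrizing nonconstant maps $\varphi$ from $\PP^1$ to smooth fibers of $\rho$, with the following properties.
\begin{itemize}
\item The morphism $\cT\to B$, $\varphi\mapsto\varphi(0)$, is smooth.
\item For very general $b\in B$, each irreducible component of the fiber $\cT_b$ is a connecting family at $b$ on $B_{\rho(b)}$.
\item Each $\varphi$ is a free rational curve in its fiber.
\end{itemize}
The last property can be arranged because the generic member passes through a generic point of its fiber.

A \textit{comb} consists of a free section $\sigma$ and points $\varphi_1,\ldots,\varphi_m\in\cT$ with $\varphi_i(0)=\sigma(t_i)$ for distinct $t_1,\ldots,t_m\in\Gamma$. Gluing gives a stable map $h\colon C\to B$.

\begin{lem}\label{smoothing}
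Every comb is a limit of free sections in the space of stable maps to $B$.
\end{lem}

\begin{proof}
For general $x\in\Gamma$, the exact sequence
\[0\to\bigoplus_i\varphi_i^*T_{B/\Gamma}(-1)\to h^*T_{B/\Gamma}(-x)\to\sigma^*T_{B/\Gamma}(-x)\to 0\]
shows that $H^1(C,h^*T_{B/\Gamma}(-x))=0$. Hence also $H^1(C,h^*T_{B/\Gamma})=0$. Blow up $\Gamma\times\mathbb A^1$ at the points $(t_i,0)$. This is a family of curves over $\mathbb A^1$ whose fiber over $0$ is $C$ and whose other fibers are $\Gamma$. By the second vanishing, there is no obstruction to deforming the $\Gamma$-morphism $h$ to nearby fibers. The deformed maps are sections, and they are free by the first vanishing and semicontinuity.
\end{proof}

We now define the families $\cH_d$. Let $\cH_{-1}$ be any component of the scheme of free sections. Given $\cH_{d-1}$, consider the combs $(\sigma,\varphi_1,\ldots,\varphi_{d+1})$ with $\sigma\in\cH_{d-1}$. They form a nonempty scheme which is smooth over $\cH_{d-1}\times\Gamma^{d+1}$. Let $P_d$ be one of its irreducible components. The scheme of free sections has countably many components. By Lemma \ref{smoothing}, the closure of one of them contains every comb in $P_d$, and we take this component to be $\cH_d$.

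\subsection{Proof of Theorem \ref{sections}}\label{proofsection}
We use induction on $d$. Let $X\to B$ be proper of relative dimension at most $d$, and suppose a very general member of $\cH_d$ lifts to $X$. Choose $k$ so that $X$ and all the objects of Section \ref{combsection} are defined over it. Let $Z\to B$ be as in Lemma \ref{reduction}. It is enough to find a pseudosection of $Z\to B$.

\medskip
\noindent\textbf{Step 1: Degeneration.} Let $(\sigma,\varphi_1,\ldots,\varphi_{d+1})$ be a $k$-generic comb in $P_d$, with attaching points $t_i$. The generic member of $\cH_d$ lifts to $Z$, and spaces of stable maps to $Z$ are proper. So the comb is the stabilization of the image of a stable map to $Z$ of the same genus (\cite[Lemma 2.5]{GHMS}). This gives lifts $s$ of $\sigma$ and $\widetilde\varphi_i$ of $\varphi_i$ such that, for each $i$, the points $s(t_i)$ and $\widetilde\varphi_i(0)$ are equal or are joined by a chain of vertical rational curves.

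Let $Z'$ be the smallest $k$-subvariety of $Z$ containing $s(\Gamma)$. It dominates $B$. If $Z'\neq Z$, then $d\geq1$ and $Z'$ has relative dimension at most $d-1$. Since the $k$-generic member $\sigma$ of $\cH_{d-1}$ lifts to $Z'$, induction gives a pseudosection of $Z'$, and we are done. From now on we assume $Z'=Z$.

\medskip
\noindent\textbf{Step 2: One of the $\varphi_i$ is independent of $s$.} By Lemma \ref{rigid}, the integers
\[\trdeg\big(k(s,\varphi_1,\ldots,\varphi_j)/k(\sigma,\varphi_1,\ldots,\varphi_j)\big),\qquad j=0,\ldots,d+1,\]
form a non-increasing sequence between $d$ and $0$. So the terms with $j=i-1$ and $j=i$ agree for some $i$. The points $\varphi_1,\ldots,\varphi_{d+1}$ are algebraically independent from one another over $k(\sigma)$, and it follows that $\varphi_i$ is independent from $s$ over $k(\sigma)$.

Put $t=t_i$, $b=\sigma(t)$ and $z=s(t)$. Independence means that $t$ is generic over $\overline{k(s)}$, and that $\varphi_i$ is generic over $\overline{k(s,t)}$ in a component $T$ of $\cT_b$. As $Z'=Z$, the point $z$ is $k$-generic in $Z$. It lies on no vertical rational curve, and hence $\widetilde\varphi_i(0)=z$.

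\medskip
\noindent\textbf{Step 3: A section over one fiber of $\rho$.} Let $V=B_t$. Let $Y$ be the component of $Z_t$ containing $z$, and $F$ the component of $Z_b$ containing $z$. Then $Y$ is non-uniruled over $V$, and $Y\to V$ is smooth over $b$. The pair $(z,\varphi_i)$ is generic in $F\times T$ over $\overline{k(b)}$, and $\varphi_i$ has a lift through $z$. Proposition \ref{key} shows that $Y$ is birational over $V$ to a product.

Since $Y\to V$ is defined over $\overline{k(t)}$, we can choose a birational $V$-map $Y\dashrightarrow F_0\times V$ defined over $\overline{k(t)}$, with $F_0$ smooth, projective and not uniruled. The point $z$ is generic in $Y$ over this field. So the map is an isomorphism near $z$, and it sends $z$ to a point $(z_0,b)$ such that $z_0$ lies on no rational curve of $F_0$. Because $V$ is rationally connected, a rational map $V\dashrightarrow F_0$ taking the value $z_0$ at $b$ must be constant. Thus there is exactly one rational section $\tau\colon B_t\dashrightarrow Z_t$ which is defined at $b$ and satisfies $\tau(b)=z$.

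\medskip
\noindent\textbf{Step 4: Descent.} By uniqueness, $\tau$ is invariant under $\Aut(\C/k(z))$. It is therefore defined over $k(z)$, and hence over $k_1(t)$, where $k_1=\overline{k(s)}$. As $t$ is $k_1$-generic, $k_1(t)$ is the function field of $\Gamma$ over $k_1$, and $B_t$ is the generic fiber of $\rho$ over $k_1$. So $\tau$ is a rational section of $Z\to B$, and its closure is a pseudosection. \qed

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{rc:intro}]
Apply Theorem \ref{sections} to $B\times\PP^1\to\PP^1$, whose sections are the morphisms $\PP^1\to B$. If a very general member of $\cH_d$ lifts to $X$, then $X\times\PP^1\to B\times\PP^1$ has a pseudosection. Its restriction to a general slice $B\times\{t\}$ gives a pseudosection of $X\to B$.
\end{proof}

\begin{rem}
A member of $\cH_d$ is obtained from a member of $\cH_{-1}$ by adding $(d+1)(d+2)/2$ curves from the fixed family $\cT$. So the rational curves of Theorem \ref{rc:intro} have degree $O(d^2)$ with respect to any polarization of $B$.
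\end{rem}

\begin{lem}\label{horizontal}
Suppose $\dim R\geq 1$. Then the general member of a $0$-witness family on $B$ is not contracted by $B\dashrightarrow R$.
\end{lem}

\begin{proof}
Choose a quadratic extension $E/\C(R)$. Since $\C(R)$ is algebraically closed in $\C(B)$, the algebra $E\otimes_{\C(R)}\C(B)$ is a field. The normalization of $B$ in this field is a double cover with no pseudosection. If the members of a family are contracted in $R$, then its general member lifts to this cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts (1) and (2)]
Part (1) is Theorem \ref{rc:intro}. In part (2) the curve $R$ has positive genus, so $B\to R$ is a morphism. Theorem \ref{sections} shows that $\gamma_B(d)$ is at most the genus of $R$. By Lemma \ref{horizontal} a general witness curve dominates $R$, which gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{arith} and \ref{torsors}]
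Write $K=\C(\Gamma)$. Choose a smooth projective model $B\to\Gamma$ of $V$ and extend $X$ to a proper $B$-scheme, say of relative dimension $d$. A general member of $\cH_d$ gives a point of $U(K)$, so it lifts. By Theorem \ref{sections} there is a pseudosection, and by Theorem \ref{ghms} every curve mapping to $B$ lifts. This proves Corollary \ref{arith}. Corollary \ref{torsors} follows from Theorem \ref{rc:intro}, because a proper rationally connected variety without rational curves is a point.
\end{proof}

\section{Rational quotients of higher dimension}\label{highersection}

In this section $r=\dim R\geq 2$, and we prove part (3) of Theorem \ref{main}.

\subsection{The lower bound}
It is known that a single family cannot in general serve for all $d$ (see the discussion in \cite[Section 1]{Qu}). We make this quantitative by testing a family against its own universal curve, and then compare with the usual normal bundle estimate.

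Fix a $d$-witness family of genus $g$ on $B$. By Lemma \ref{horizontal}, the image in $R$ of a general member is an integral curve. Let $M'$ be the closure of the set of these images in the Hilbert scheme of $R$. It is a projective variety, and we write $\mu=\dim M'$. The curves cover a dense subset of $R$, so $\mu\geq 1$.

\begin{lem}\label{many}
We have $\mu\geq d+r$.
\end{lem}

\begin{proof}
Choose an elliptic curve $E$ which is not an isogeny factor of $\Alb(B)$. Choose finite surjections $M'\to\PP^\mu$ and $E^\mu\to\PP^\mu$, and let $M''$ be a component of their fiber product which surjects onto $M'$. Let $\mathcal U\subseteq M''\times R$ be the pullback of the universal curve. Let $B'\to B$ be a projective birational morphism resolving the map to $R$, and put $X=B'\times_R\mathcal U$. Then $X\to B$ is proper of relative dimension $\mu+1-r$, and a general member of our family lifts to $X$.

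Suppose $P\subseteq X$ is a pseudosection. The map $P\to E^\mu$ is constant on the general fibers of $P\to B$, so it factors through a rational map $B\dashrightarrow E^\mu$. This map is constant by the choice of $E$. As $M''\to E^\mu$ is finite, $P$ lies over a single point of $M''$, and so its image in $R$ lies in a curve. This is impossible, since $P$ dominates $R$ and $r\geq 2$. Hence $X\to B$ has no pseudosection, and the witness property forces $\mu+1-r>d$.
\end{proof}

\begin{lem}\label{few}
We have $\mu\leq g+r-2$.
\end{lem}

\begin{proof}
Over a smooth dense open subset of $M'$, the normalization of the universal curve is a smooth family. Let $h\colon C\to R$ be its member at a general point $m$, and let $g'\leq g$ be the genus of $C$. Let $N$ be the quotient of $h^*T_R/T_C$ by its torsion. These curves cover $R$ and $R$ is not uniruled, so $\deg h^*K_R\geq 0$ by \cite{MM}. Thus $\deg N\leq 2g'-2$.

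The characteristic map $T_mM'\to H^0(C,N)$ is injective. Indeed, a tangent vector to the Hilbert scheme is a homomorphism from the ideal sheaf of $h(C)$ to $\cO_{h(C)}$, and it is determined at the generic point of this integral curve. Let $N'\subseteq N$ be the subsheaf generated by the image. It has rank $r-1$ because the curves cover $R$, and so $\deg N'\leq 2g'-2$. Since $N'$ is a globally generated bundle on a curve, $r-2$ general sections give an exact sequence
\[0\to\cO_C^{\oplus(r-2)}\to N'\to\det N'\to 0.\]
A line bundle of degree at most $2g'-2$ has at most $g'$ independent sections. Hence $\mu\leq h^0(N')\leq r-2+g'$.
\end{proof}

Lemmas \ref{many} and \ref{few} together give $g\geq d+2$.

\subsection{The upper bound}
Let $n=\dim B$ and fix a finite morphism $\nu\colon B\to\PP^n$. Let $\delta$ be its degree, put $L=\nu^*\cO(1)$, and set $w=(K_B+(n+1)L)\cdot L^{n-1}$. The next proposition completes the proof of Theorem \ref{main}.

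\begin{prop}
For every $d\geq 0$ we have $\gamma_B(d)\leq 1-\delta+\frac12(\delta d+1)w$.
\end{prop}

\begin{proof}
Let $m=\delta d+1$, and for a morphism $f\colon\PP^1\to\PP^n$ of degree $m$ put $C_f=\PP^1\times_{\PP^n}B$. For general $f$ this curve is smooth by Kleiman's transversality theorem, and it is connected by \cite{FH}. Its class in $B$ is $mL^{n-1}$, so by the Hurwitz formula its genus is $1-\delta+mw/2$. We show that the curves $C_f$ form a $d$-witness family.

Let $X\to B$ be proper of relative dimension at most $d$, and suppose $C_f$ lifts to $X$ for $k$-generic $f$. By Lemma \ref{reduction} we may assume $X$ is projective. Over the open subset of $\PP^n$ where $\nu$ is \'etale, form the Weil restriction of $X$ along $\nu$, and extend it to a projective $\PP^n$-scheme $X'$. Then $X'$ has relative dimension at most $\delta d$, and $f$ lifts to $X'$.

Lemma \ref{reduction} gives a variety $Z$ which is non-uniruled over $\PP^n$ of relative dimension $e\leq\delta d$, together with a lift $s\colon\PP^1\to Z$ of $f$ through a $k$-generic point. The curve $s$ is free, so $\Mor(\PP^1,Z)$ has dimension $-K_Z\cdot s+n+e$ at $s$. This dimension is at least $\trdeg(k(f)/k)=(n+1)m+n$. If $H$ denotes the pullback of a hyperplane to $Z$, we obtain
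\[(K_Z+nH)\cdot s\leq e-m<0.\]
By Proposition \ref{adjunction}, $Z\to\PP^n$ has a rational section, and therefore $X'\to\PP^n$ has a pseudosection. Let $P$ be its generic fiber. The defining property of the Weil restriction gives a morphism from $P\otimes_{\C(\PP^n)}\C(B)$ to the generic fiber of $X\to B$. Its image is rationally connected, and the closure of this image is a pseudosection of $X\to B$.
\end{proof}

\appendix

\section{An adjunction computation}\label{appendix}

This appendix contains the proof of Proposition \ref{adjunction}. We use the following form of adjunction (\cite[Section 4.1]{Kol13}). Let $G$ be a normal variety, $S$ a prime divisor, and $\Theta$ an effective $\Q$-divisor not containing $S$, such that $K_G+S+\Theta$ is $\Q$-Cartier. Then its pullback to the normalization $S^\nu$ is $\Q$-linearly equivalent to $K_{S^\nu}$ plus an effective $\Q$-divisor.

\begin{proof}[Proof of Proposition \ref{adjunction}]
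Let $\Delta$ be one half of the sum of the pullbacks of $2n$ general hyperplanes. Then $(Y,\Delta)$ is klt and $\Delta\sim_\Q nH$. Since $K_Y+\Delta$ is not pseudoeffective, \cite[Corollary 1.3.3]{BCHM} gives a birational contraction $Y\dashrightarrow Y'$ to a $\Q$-factorial projective variety and a Mori fiber space $q\colon Y'\to Y_0$. Here $q$ has relative Picard number one, and $-(K_{Y'}+nH')$ is $q$-ample, where $H'$ is the pushforward of $H$.

Let $G$ be a very general fiber of $q$. It is a normal projective variety of some dimension $m\geq 1$. Put $D=H'|_G$. As $H'$ is effective and $q$ has relative Picard number one, $D$ is nef. Hence
\begin{equation}\label{antiample}
-(K_G+jD)\text{ is ample for }0\leq j\leq n.
\end{equation}
Let $U\subseteq Y'$ be the open set over which $Y$ and $Y'$ are isomorphic. Let $\psi\colon G\cap U\to\PP^n$ be the induced morphism, and let $a\leq n$ be the dimension of its image. Because $Y$ is non-uniruled over $\PP^n$, a very general point of $G$ lies on no rational curve on which $\psi$ is constant.

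For $0\leq j\leq\min(a,m-1)$ we construct the normalization $G_j$ of a subvariety of $G$ of codimension $j$ through a very general point. It will satisfy $\dim\psi(G_j)=a-j$, and it will carry an effective $\Q$-divisor $\Theta_j$ with
\begin{equation}\label{cut}
K_{G_j}+\Theta_j\sim_\Q(K_G+jD)|_{G_j}.
\end{equation}
Start with $G_0=G$ and $\Theta_0=0$. Given $G_j$, choose a very general hyperplane. The corresponding divisor on $Y'$ pulls back to an effective $\Q$-Cartier $\Q$-divisor $D_j$ on $G_j$. Over $U$ it is a very general member of a base point free linear system. Let $S$ be a component of $D_j$ which meets the preimage of $U$. Then $S$ has coefficient one in $D_j$ by Bertini's theorem, it is not a component of $\Theta_j$, and it passes through a very general point. We take $G_{j+1}=S^\nu$ and obtain \eqref{cut} by applying adjunction to $K_{G_j}+\Theta_j+D_j$.

Suppose $a<m$. Then $G_a$ has positive dimension and $\psi$ is constant on it. By \eqref{antiample} and \eqref{cut}, $K_{G_a}$ has negative degree on a general complete intersection curve. So $G_a$ is uniruled by \cite{MM}, which is a contradiction. Thus $a=m\leq n$.

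Now $C=G_{m-1}$ is a smooth curve on which $\psi$ is nonconstant. From \eqref{cut} and the case $j=n$ of \eqref{antiample} we get
\[-2\leq\deg K_C\leq (K_G+(m-1)D)\cdot C<-(n-m+1)\,D\cdot C.\]
Moreover $D\cdot C\geq\deg(\psi|_C)^*\cO(1)\geq 1$. It follows that $m=n$ and that $\psi$ maps $C$ isomorphically onto a line.

Each cut was made on a variety whose image under $\psi$ had dimension at least two. By Bertini's theorem there was only one choice of $S$ at each step, so $C$ is birational to the full preimage of a general line. Therefore $\psi$ is birational. As $G$ is a very general fiber of $q$, the map $Y\dashrightarrow Y_0\times\PP^n$ is birational. Replacing $Y_0$ by a resolution completes the proof.
\end{proof}

\end{document}
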